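\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\dR}{\mathrm{dR}}
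\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title{Mumford curves and multiplicities in unitary completions
for $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Soient $F\neq\Qp$ un corps $p$-adique et $\pi$ une représentation
supercuspidale de niveau zéro de $\PGL_2(F)$. Pour tout $n$, le complété
unitaire universel de $\pi$ admet un quotient $\Pi^{\oplus n}$ avec $\Pi$
topologiquement irréductible, et $\pi$ est dense dans la puissance
$n$-ième d'une représentation unitaire admissible non nulle.
\end{abstract}
\renewcommand{\abstractname}{Abstract}
\begin{abstract}
Let $F\neq\Qp$ be a $p$-adic field and $\pi$ a supercuspidal
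representation of depth zero of $\PGL_2(F)$. We show that, for every $n$,
the universal unitary completion of $\pi$ has a quotient $\Pi^{\oplus n}$
with $\Pi$ topologically irreducible, and that $\pi$ is dense in the $n$-th
power of a nonzero admissible unitary representation. Thus the multiplicity
one property behind the classification of completions by Hodge filtrations
over $\Qp$ fails over every other $p$-adic field. The examples come from
continuous functions on the quotient by a generic cocompact lattice. The
proof uses the formal Picard group of the first Drinfeld covering.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Unitary completions and the $p$-adic Langlands correspondence}

Let $F$ be a finite extension of $\Qp$ and $\pi$ a supercuspidal
representation of $\GL_2(F)$, with $p$-adic coefficients and unitary
central character. A two-dimensional de Rham representation with
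Hodge--Tate weights $0,1$, whose Weil--Deligne representation matches
$\pi$, is specified by its Hodge filtration. This is a point of
$(\mathbf P^1)^{[F:\Qp]}$. According to a principle of Breuil, the choice
of this point should correspond to the choice of a unitary completion of
$\pi$. The universal unitary completion $\hat\pi$ should then account for
the whole family of Galois representations at once; see the introduction of
\cite{BS}.

For $F=\Qp$ the principle is a theorem. By Colmez \cite{Cz} and Colmez,
Dospinescu and Pa\v sk\=unas \cite{CDP}, the absolutely irreducible
admissible unitary completions of $\pi$ are indexed by $\mathbf P^1$, and
each contains $\pi$ exactly once. Pan \cite{Pan} and Dospinescu and Le Bras
\cite{DLB} related them to the Drinfeld tower. Pei
\cite[Théorème 1.4.2]{Pei} classified all proper quotients of $\hat\pi$.
They have finite length, with constituents in this family, and none has the
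form $\Pi^{\oplus2}$ with $\Pi\neq0$. For $p\geq5$ the correspondence now
also has a categorical form \cite{DEG}.

Much less is known for $F\neq\Qp$. Breuil and Pa\v sk\=unas \cite{BP} found
more irreducible representations modulo $p$ than there are Galois
representations. In characteristic zero, Pa\v sk\=unas \cite{Pas}
constructed admissible completions by a local method. Patching attaches a
Banach representation $V(r)$ to a Galois representation $r$, and for $r$ in
the above family lying on an automorphic component, $V(r)$ contains $\pi$
exactly once \cite{CEG,Py}. There are also bounds on the size of admissible
representations that have an infinitesimal character \cite{Sor}.

These results leave open whether the completions of a given $\pi$ are
governed by two-dimensional Galois representations. Direct sums and
restriction of scalars produce completions containing $\pi$ several times,
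so the first test is the following.

\begin{question}\label{question}
Let $\Pi$ be an irreducible quotient of $\hat\pi$, or a nonzero admissible
unitary completion of $\pi$. After a finite extension of scalars, is there
a nonzero map from $\Pi$ to a unitary Banach representation containing
$\pi$ exactly once?
\end{question}

We show that the answer is no in both cases, for every $F\neq\Qp$ and every
$p$. It remains no if ``exactly once'' is replaced by any bound depending
on $\pi$.

\subsection{Cocompact lattices and Hodge filtrations}

From now on $G=\PGL_2(F)$ and $\pi$ is a supercuspidal representation of
$G$ of depth zero. Let $G^+\subset G$ be the subgroup of index two that
preserves the types of the vertices of the Bruhat--Tits tree. Then
$\pi|_{G^+}=\pi_0\oplus\pi_1$. By a \emph{lattice} we mean a torsion-free
discrete cocompact subgroup $\Gamma\subset G^+$. It is free, say of rank
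$n+1$, and the spaces
\[
H_i=\Hom_{G^+}\bigl(\pi_i,C^0(\Gamma\backslash G^+,L)\bigr),\qquad i=0,1,
\]
have dimension $n$. Let $J(\Gamma)$ be the image of
$(\hat\pi_0\otimes H_0)\oplus(\hat\pi_1\otimes H_1)$ in
$C^0(\Gamma\backslash G^+,L)$, with the quotient topology.

The graded space $H(\Gamma)=H_0\oplus H_1$ occurs in the de Rham cohomology
of a covering of the Mumford curve of $\Gamma$. It thereby acquires Hodge
filtrations, and its graded subspaces have a degree (Definition
\ref{defdeg}). A continuous linear form on $J(\Gamma)$ defines a graded
linear map $H(\Gamma)\to\hat\pi^*$. Our first result holds for every $F$.

\begin{theorem}[Theorem \ref{degree}]
Let $\Gamma_1,\dots,\Gamma_m$ be lattices and $\lambda_j\in J(\Gamma_j)^*$.
The kernel of $\sum_j\lambda_j:\bigoplus_jH(\Gamma_j)\to\hat\pi^*$ has
degree $\geq0$.
\end{theorem}

To prove it we integrate the $\lambda_j$ to homomorphisms of formal Picard
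groups, and compare the dimensions of the two fibres of the kernel.

\subsection{Generic lattices}

When $\Gamma$ moves, the filtrations attached to different embeddings of
$F$ move independently. If there are at least two embeddings, this leaves
almost no room for subspaces of degree $\geq0$.

\begin{theorem}[Proposition \ref{dense} and Theorem \ref{main}]
Suppose $F\neq\Qp$. Every lattice has arbitrarily small deformations
$\Gamma$ for which a basis of $H_0$ defines a surjection
\[
\hat\pi_0\twoheadrightarrow J(\Gamma)^{\oplus n}.
\]
\end{theorem}

For such $\Gamma$, all nonzero maps
$\hat\pi_0\to C^0(\Gamma\backslash G^+,L)$ have the same image. For a
congruence lattice, by contrast, eigenforms with different Hecke
eigenvalues give independent images.

\subsection{Quotients of $\hat\pi$}

As an application we answer Question \ref{question}.

\begin{theorem}[Corollaries \ref{appl} and \ref{mult}]\label{intro}
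Suppose $F\neq\Qp$. There is a finite extension $L/\Qp$ over which, for
every $n\geq1$, there exist

(i) a topologically irreducible unitary Banach representation $\Pi$ of $G$
and a surjection $\hat\pi\to\Pi^{\oplus n}$;

(ii) a nonzero admissible unitary Banach representation $\Pi$ of $G$ and a
map $\pi\to\Pi^{\oplus n}$ with dense image.

\noindent
In both cases $\pi$ has multiplicity at least $n$ in every Banach
representation, over any finite extension of $L$, that receives a nonzero
map from $\Pi$.
\end{theorem}

\begin{remark}
(i) For $n\geq2$, these completions have no nonzero map to any of the
representations $V(r)$ above.

(ii) We do not prove that a single $\Pi$ can be chosen both irreducible and
admissible. Nor do we know whether the representations in Theorem
\ref{intro}(ii) have an infinitesimal character.
\end{remark}

\section*{Notation}

The field $F$ has ring of integers $\OO_F$, uniformizer $\varpi$ and
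residue field $\Fq$. We write $\mathscr T$ for the Bruhat--Tits tree and
$G_s$ for the stabilizer of a vertex $s$. Vertices have type $0$ or $1$,
the standard vertex has type $0$, and edges have length $1$.

The coefficient field $L$ is finite over $\Qp$, with ring of integers
$\OO_L$ and uniformizer $\varpi_L$. Maps between Banach representations are
continuous and equivariant, and $\Pi^+$ is the unit ball of a unitary
representation $\Pi$.

Put $\Delta=\mathbb F_{q^2}^\times/\Fq^\times$ and let $\Delta^2$ be its
subgroup of squares. We fix a character $\theta:\Delta\to L^\times$ with
$\theta^2\neq1$. Let $\sigma$ be the cuspidal representation of
$\PGL_2(\Fq)$ attached to $\{\theta,\theta^{-1}\}$. It is self-dual and
absolutely irreducible of dimension $q-1$, and all irreducible cuspidal
representations arise in this way. For an $L[\Delta]$-module $V$, we write
$V^\pm$ for its $\theta^{\pm1}$-eigenspace.

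A finite extension $K/F$, with uniformizer $\varpi_K$ and residue field
$k$, is chosen in Section \ref{cover}. We take $L$ large enough to realize
$\sigma$ and to receive all $[K:\Qp]$ embeddings $\iota:K\to L$. A
subscript $\iota$ denotes base change along $\iota$.

\section{Preliminaries}

\subsection{Universal unitary completions}

We have $\pi=\mathrm{ind}_{\PGL_2(\OO_F)}^G\sigma=\bigoplus_s\sigma_s$,
where $s$ runs over the vertices of $\mathscr T$. The vertices of type $i$
give $\pi_i$. An invariant norm on $\sigma$ induces a sup norm on $\pi$,
and the completion is $\hat\pi$ by \cite[Proposition 1.17]{Em}. So
$\hat\pi=\Ind_{G^+}^G\hat\pi_0$, and $\hat\pi^*$ is the space of bounded
families in $\prod_s\sigma_s^*$.

\begin{lemma}\label{symmetric}
Every invariant bilinear form on $\sigma$ is symmetric.
\end{lemma}
\begin{proof}
A nonzero invariant form is nondegenerate, and is symmetric or alternating.
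The restriction of $\sigma$ to the diagonal torus is the regular
representation. The form is therefore nondegenerate on the line fixed by
the torus, so it is not alternating.
\end{proof}

A unitary Banach representation $\Pi$ of $G$ or $G^+$ is \emph{residually
of finite type} if $\Pi^+/\varpi_L$ is finitely generated. This holds for
$\hat\pi_i$, and passes to finite sums, quotients and induction from $G^+$
to $G$. Part (i) below is \cite[Lemme 3.2.1]{Pei}, which extends
\cite[Proposition 3.2]{CDN23}. It is stated there for $\GL_2(\Qp)$.

\begin{lemma}\label{nakayama}
Let $\Pi$ be residually of finite type.

(i) A map with dense image from a unitary Banach representation to $\Pi$ is
surjective.

(ii) If $\Pi\neq0$, then $\Pi$ has a topologically irreducible quotient.
\end{lemma}
\begin{proof}
Choose $x_1,\dots,x_r\in\Pi^+$ generating $\Pi^+/\varpi_L$. A dense
subspace contains elements $y_i\in x_i+\varpi_L\Pi^+$. By successive
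approximation, each element of $\Pi^+$ is a sum
$\sum_{j\geq0}\varpi_L^j\sum_ia_{ij}y_i$, with $a_{ij}$ in the group ring
over $\OO_L$. In (i), the same series converges for preimages of the $y_i$.
In (ii), no proper closed subrepresentation contains such a family $(y_i)$.
So the union of a chain of them is not dense, and Zorn's lemma applies.
\end{proof}

\subsection{The first Drinfeld covering}\label{cover}

Let $\Omega$ be the Drinfeld half-plane over $F$. We use the quotient by
$\Fq^\times$ of its tame covering with group $\mathbb F_{q^2}^\times$. The
covering is constructed in \cite{Dr}; see \cite{CDN20} for its model over a
finite extension of $F$. Its reduction was computed by Teitelbaum \cite{Te}
and Wang \cite{Wa}.

\begin{theorem}[\cite{Dr,Te,Wa}]\label{drinfeld}
There are a finite extension $K/F$ and a $G^+$-equivariant $\Delta$-torsor
$\Sigma\to\Omega_K$ with the following property. The affinoid of $\Sigma$
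above a vertex $s$ has good reduction, and $G_s$ acts on the reduction
through $\PGL_2(\Fq)$. As an equivariant covering of
$\mathbf P^1\smallsetminus\mathbf P^1(\Fq)$, and up to inversion in
$\Delta$, this reduction is the quotient by $\Fq^\times$ of the curve
\[
(xy^q-x^qy)^{q-1}=-1,
\]
on which $\GL_2(\Fq)$ acts linearly and $\mathbb F_{q^2}^\times$ by scalars.
\end{theorem}

Let $C_s$ be the smooth compactification of this reduction. The equation
shows that each geometric component of $C_s$ is a covering of $\mathbf P^1$
with group $\Delta^2$, totally ramified above $\mathbf P^1(\Fq)$. We use
the following preimages under $\Sigma\to\mathscr T$:
\begin{itemize}
\item $W_s$ lies above the open ball of radius $1$ about $s$;
\item $U_s$ lies above the closed ball of radius $1/2$ about $s$;
\item $A_e$ lies above the open edge $e$, and $U_e$ above its midpoint.
\end{itemize}

Since $p\nmid|\Delta|$, the covering is of Kummer type over each edge
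\cite[\S6.3]{Be}. After enlarging $K$, therefore, $A_e$ is a disjoint union
of open annuli, each stable under $\Delta^2$. After enlarging $K$ again,
the vertices and midpoints define a $G^+\times\Delta$-equivariant
semistable model $\X$ of $\Sigma$ over $\OO_K$. Its special fibre consists
of the $C_s$, joined by projective lines above the midpoints. The group
$\Delta^2$ fixes every node and both its branches. We may assume that all
irreducible components and nodes are defined over $k$, and that each of the
(at most two) connected components of $\X$ has an $\OO_K$-point.

The group $\Delta^2$ acts trivially on $H^0_\dR(A_e)$ and $H^1_\dR(A_e)$.
So a form $\omega\in\Omega^1(A_{e,\iota})^\pm$ has a unique primitive
$\int_e\omega\in\OO(A_{e,\iota})^\pm$. For an endpoint $s$ of $e$, let
$\res_{s,e}$ be the sum of the residues along the annuli of $A_e$, oriented
away from $s$.

\begin{proposition}\label{local}
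The $G_s$-representations $H^1_\dR(W_{s,\iota})^\pm$ are isomorphic to
$\sigma_s^*$. The formula
\[
\langle\omega,\eta\rangle_s
 =\sum_{e\ni s}\res_{s,e}\bigl(\textstyle(\int_e\omega)\,\eta\bigr)
\]
defines a perfect invariant pairing between the $+$ part and the $-$ part.
\end{proposition}
\begin{proof}
The space $W_s$ is a union of basic wide opens. The classes in
$H^1_\dR(W_s)$ with zero residues form $H^1_{\mathrm{cris}}(C_s)\otimes K$,
and on them the formula computes the cup product up to sign
\cite[\S4]{Col}, \cite{BC}. They include the $\pm$ parts. Automorphisms of
$C_s$ have the same traces on crystalline and $\ell$-adic cohomology
\cite{KM}, so the first assertion follows from \cite{DL}.
\end{proof}

For each $\iota$ and each sign, we fix such isomorphisms at two adjacent
vertices and transport them by $G^+$.

\subsection{Lattices and Hodge filtrations}\label{lattices}

Let $\Gamma$ be a lattice of rank $n+1$. It acts freely on $\mathscr T$.
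Choose a set $T$ of representatives of its orbits on vertices. If $T$ has
$\nu$ vertices of each type, then $\Gamma\backslash\mathscr T$ has
$(q+1)\nu$ edges, so $n=(q-1)\nu$. Evaluation at $1$ gives
\[
H=H(\Gamma)=H_0\oplus H_1=(\hat\pi^*)^\Gamma=\bigoplus_{t\in T}\sigma_t^*,
\qquad \dim H_0=\dim H_1=n.
\]
Put $B=(\hat\pi_0\otimes H_0)\oplus(\hat\pi_1\otimes H_1)$ and
\[
\mathrm{ev}:B\to C^0(\Gamma\backslash G^+,L),\qquad
\mathrm{ev}(x\otimes v)(g)=v(gx).
\]
Then $J(\Gamma)=B/\ker(\mathrm{ev})$ is nonzero and residually of finite
type. Let $\Pi(\Gamma)$ be the closure of $\mathrm{ev}(B)$. It is
admissible, since $C^0(\Gamma\backslash G^+,L)$ restricts to
$C^0(G_s,L)^\nu$ on $G_s$. The dual $B^*$ is the space of graded linear
maps $H\to\hat\pi^*=\hat\pi_0^*\oplus\hat\pi_1^*$.

The curve $X=\Gamma\backslash\Sigma$ is proper and smooth, with model
$\X_\Gamma=\Gamma\backslash\X$. It is covered by the $W_t$, $t\in T$. The
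cohomology of the annuli has no $\pm$ part, so Mayer--Vietoris gives
isomorphisms $H^1_\dR(X_\iota)^\pm\cong H$. Let $\Fil^\pm_\iota\subset H$
be the image of $H^0(X_\iota,\Omega^1)^\pm$. Thus
\[
H/\Fil_\iota^\pm=H^1(X_\iota,\OO)^\pm .
\]
The sum $\sum_{t\in T}\langle\ ,\ \rangle_t$ becomes a nondegenerate
bilinear form $\langle\ ,\ \rangle_\iota$ on $H$. It is symmetric by Lemma
\ref{symmetric}, and $H_0^\perp=H_1$.

\begin{lemma}\label{lagrange}
We have $\dim\Fil^\pm_\iota=n$ and $\Fil^-_\iota=(\Fil^+_\iota)^\perp$.
\end{lemma}
\begin{proof}
The curve $\Gamma\backslash\Omega$ has genus $n+1$. On it,
$\OO_{X_\iota}^\pm$ is a torsion line bundle without nonzero sections, so
Riemann--Roch gives the dimension. For global forms $\omega,\eta$, each
edge of $\Gamma\backslash\mathscr T$ contributes twice to
$\langle\omega,\eta\rangle_\iota$, with opposite orientations. Hence
$\langle\omega,\eta\rangle_\iota=0$.
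\end{proof}

\begin{definition}\label{defdeg}
Give $\bigoplus_{j=1}^mH(\Gamma_j)$ the direct sum grading and filtrations.
The \emph{degree} of a graded subspace $H'$ is
\[
\deg H'=\sum_{\iota,\pm}
\Bigl(\dim(H'\cap\Fil^\pm_\iota)-\tfrac12\dim H'\Bigr).
\]
\end{definition}

\section{Formal Picard groups}

We use the formal Picard functors $P_\X$ and $P_{\X_\Gamma}$ of Appendix
\ref{A}. By Lemma \ref{A1}, the module $\Lie P_\X=H^1(\X,\OO)$ is
profinite and torsion-free.

\subsection{Bounded de Rham classes}

\begin{lemma}\label{rho}
For each $\iota$ and each sign there is a $G^+$-equivariant linear map
\[
\rho^\pm_\iota:\hat\pi^*\to
\bigl(H^1(\X,\OO)\otimes_{\OO_K,\iota}L\bigr)^\pm
\]
with the following properties.

(i) On the unit ball of $\hat\pi^*$, with the product topology, it is
bounded and continuous.

(ii) For every lattice $\Gamma$, its restriction to $H(\Gamma)$ is the
projection to $H^1(X_\iota,\OO)^\pm$ followed by pullback.
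\end{lemma}
\begin{proof}
The $U_s$ are the generic fibres of an open covering $(\U_s)$ of $\X$. The
double intersections $\U_e$ have generic fibres $U_e$, and there are no
triple intersections. The \v Cech map
$\delta:\prod_e\OO(\U_e)\to H^1(\X,\OO)$ is continuous. Indeed, modulo
$p^j$ and on a quasi-compact open, it depends on finitely many coordinates
modulo $p^j$.

For $\omega\in\Omega^1(W_{s,\iota})^\pm$, put
$\|\omega\|_s=\max_{e\ni s}\sup_{U_e}|\int_e\omega|$. These seminorms are
permuted by $G^+$. At two adjacent vertices, choose linear sections of
$\Omega^1(W_{s,\iota})^\pm\to\sigma_s^*$. Move them to the other vertices
by chosen elements of $G^+$. In this way every $x\in\hat\pi^*$ is
represented by a family $(\omega_s)$ with $\sup_s\|\omega_s\|_s\leq C\|x\|$.
For any bounded family representing $x$, set
\[
h_e=\textstyle\bigl(\int_e\omega_s-\int_e\omega_{s'}\bigr)\big|_{U_e},
\qquad \rho^\pm_\iota(x)=\delta\bigl((h_e)_e\bigr),
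\]
where $e=\{s,s'\}$ and $s$ has type $0$.

Suppose that $\omega_s=dh_s$ for all $s$, with
$h_s\in\OO(W_{s,\iota})^\pm$. The maximum principle gives
$\sup_{U_s}|h_s|=\|\omega_s\|_s$. So $(h_e)$ is the coboundary of a bounded
family, and $\delta$ kills it. Hence $\rho^\pm_\iota(x)$ is independent of
the representative, which gives equivariance. Computing with the chosen
sections gives (i). If $x$ is $\Gamma$-invariant, take a $\Gamma$-invariant
representative. Then $(\omega_s,h_e)$ is a hypercocycle for the class $x$
on $X_\iota$, which gives (ii).
\end{proof}

\subsection{Integration of linear forms}

Let $\varepsilon\in\OO_L[\Delta]$ be the sum of the idempotents of $\theta$
and $\theta^{-1}$. For a $\Zp[\Delta]$-module $N$, put
$N^\varepsilon=\varepsilon(N\otimes_{\Zp}\OO_L)$. Fix a lattice $\Gamma$
and set
\[
\PP=P_\X^\varepsilon,\qquad \GG=P_{\X_\Gamma}^\varepsilon,\qquad
\JJ_s=P_{C_s}^\varepsilon ,
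\]
where $P_{C_s}$ is the formal group of the Jacobian of $C_s$. Since
$\X_\Gamma$ is a proper semistable curve, $\GG$ is a formal Lie group over
$\OO_K$, and
\begin{equation}\label{lie}
\Lie\GG[1/p]=\bigoplus_{\iota,\pm}H/\Fil^\pm_\iota .
\end{equation}

For vertices $s,t$, let $M_{s,t}\subset\Hom_L(\sigma_t^*,\sigma_s^*)$ be
the $\OO_L$-span of the elements $g\in G^+$ with $gt=s$. It is zero if the
types differ. Otherwise it is a finitely generated submodule of full rank,
because $\sigma$ is absolutely irreducible.

\begin{lemma}\label{special}
(i) On $k$-algebras, $\PP_k=\prod_s\JJ_s$ and $\GG_k=\prod_{t\in T}\JJ_t$.
In particular $\GG$ is $p$-divisible.

(ii) $\dim\JJ_s=[L:\Qp](q-1)$.

(iii) The action of $G^+$ induces $\OO_L$-linear maps
$M_{s,t}\to\Hom(\JJ_t,\JJ_s)$, compatible with composition.
\end{lemma}
\begin{proof}
(i) Let $R$ be a finite local $k$-algebra with residue field $k$. For $\X$
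and for $\X_\Gamma$, restriction of $R$-points of the formal Picard functor
to the normalization of the special fibre is surjective. The kernel is a
quotient of $\prod_{\text{nodes}}(1+\mathfrak m_R)$. The group $\Delta^2$
acts trivially on this product, so $\varepsilon$ kills it. The projective
lines contribute nothing.

(ii) By Proposition \ref{local}, $H^1_{\mathrm{cris}}(C_s)^\varepsilon$ has
rank $2[L:\Qp](q-1)$ over $W(k)$. The idempotent $\varepsilon$ is stable
under inversion in $\Delta$. By Serre duality,
$H^1(C_s,\OO)^\varepsilon$ and $H^0(C_s,\Omega^1)^\varepsilon$ therefore
have the same dimension, which is half this rank.

(iii) The rational Dieudonné module of $\JJ_t$ is a subquotient of
$H^1_{\mathrm{cris}}(C_t)^\varepsilon[1/p]$, so it is $\sigma_t^*$-isotypic
over $L[G_t]$. An element of $\OO_L[G_t]$ that kills $\sigma_t^*$ therefore
kills $\JJ_t$.
\end{proof}

Put $M=\prod_s\bigoplus_{t\in T}M_{s,t}$. This is a compact $\OO_L$-module
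with $M[1/p]=B^*$ and $B=\Hom^{\mathrm{cont}}_{\OO_L}(M,L)$. By Lemma
\ref{special}, each $\lambda\in M$ defines a homomorphism
$\lambda_k:\GG_k\to\PP_k$.

\begin{definition}
A homomorphism $f:\GG\to\PP$ \emph{integrates} $\lambda\in M$ if
$f_k=\lambda_k$ and
\[
(\Lie f)(v\bmod\Fil^\pm_\iota)=\rho^\pm_\iota(\lambda(v))
\quad\text{for all $v\in H$, all $\iota$ and both signs.}
\]
Let $\Lambda\subset M$ be the $\OO_L$-module of those $\lambda$ that can be
integrated.
\end{definition}

\begin{lemma}\label{closed}
The module $\Lambda$ is closed in $M$.
\end{lemma}
\begin{proof}
Write $\GG=\operatorname{Spf}S$. The group $\Hom(\GG,\PP)$ is closed in the
profinite group $\PP(S)$, so it is compact. The maps $f\mapsto f_k$ and
$f\mapsto\Lie f$ are continuous, by functoriality of the topology on $\PP$.
The map $\lambda\mapsto\lambda_k$ is continuous, because its $s$-component
on a finite ring depends only on the $s$-component of $\lambda$ modulo a
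power of $p$. With Lemma \ref{rho}(i), this shows that the pairs
$(\lambda,f)$ with $f$ integrating $\lambda$ form a closed subset of
$M\times\Hom(\GG,\PP)$. Its projection $\Lambda$ is compact.
\end{proof}

The next lemma is a variant of Drinfeld's rigidity lemma \cite[\S1.1]{Ka}.

\begin{lemma}\label{rigid}
There is an integer $c$ such that, for all $\lambda\in M$ and $m\geq0$, the
relation $p^m\lambda\in\Lambda$ implies $p^c\lambda\in\Lambda$.
\end{lemma}
\begin{proof}
Choose $c$ with $(1+\varpi_Kx)^{p^c}\in1+p^2\OO_K[x]$. Let $f$ integrate
$p^m\lambda$. Write $\GG[p^m]=\operatorname{Spf}R$, with $R$ finite flat
and local over $\OO_K$. The restriction of $f$ is an element $y\in\PP(R)$
killed by $p^m$. It vanishes in $\PP(R/\varpi_K)$, since
$f_k=p^m\lambda_k$.

By Lemma \ref{A2}(i) and the choice of $c$, the element $p^cy$ vanishes in
$\PP(R/p^2)$. By the same lemma, the logarithm identifies the kernel of
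$P_\X(R)\to P_\X(R/p^2)$ with $H^1(\X,\OO)\otimes_{\OO_K}p^2R$. This group
is torsion-free, so $p^cy=0$.

The map $[p^m]$ on $\GG$ is finite and faithfully flat. By Lemma
\ref{A2}(iii), $p^cf=f'\circ[p^m]$ for a homomorphism $f':\GG\to\PP$. The
groups $\Hom(\GG_k,\PP_k)$ and $\Lie\PP$ are torsion-free, so $f'$
integrates $p^c\lambda$.
\end{proof}

\begin{proposition}\label{integrate}
We have $J(\Gamma)^*\subset\Lambda[1/p]$.
\end{proposition}
\begin{proof}
Evaluation at $g\in G^+$ is the element $\lambda_g:v\mapsto g^{-1}v$ of
$M$. By Lemma \ref{rho}(ii), it is integrated by pullback along
$\X\to\X_\Gamma$ followed by the action of $g^{-1}$.

By Lemmas \ref{closed} and \ref{rigid}, the saturation $\Lambda'$ of
$\Lambda$ in $M$ equals $\{\lambda:p^c\lambda\in\Lambda\}$ and is closed.
The compact torsion-free module $M/\Lambda'$ is a product of copies of
$\OO_L$ \cite[\S1]{ST}. Hence $\Lambda'[1/p]$ is the annihilator of a
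subspace $B'\subset B$. All the $\lambda_g$ kill $B'$, so
$B'\subset\ker(\mathrm{ev})$.
\end{proof}

\subsection{The degree inequality}

\begin{lemma}\label{semicont}
Let $\mathscr H$ be a formal Lie group over $\OO_K$ and
$f:\mathscr H\to\PP$ a homomorphism. Then
\[
\dim_K\ker(\Lie f)[1/p]\leq\dim\ker f_k .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{A2}(ii) and Schlessinger's criterion \cite{Sch}, the functor
$\ker f$ is pro-represented by a complete noetherian local $\OO_K$-algebra
$R$. Let $\mathfrak p$ be its augmentation ideal. The completion of
$R_{\mathfrak p}$ is the ring of a formal group over $K$, so it is regular
by Cartier's theorem. The left side is therefore
$\operatorname{ht}\mathfrak p$. Since $R/\mathfrak p=\OO_K$, we have
$\operatorname{ht}\mathfrak p\leq\dim R-1\leq\dim R/\varpi_K$.
\end{proof}

\begin{theorem}\label{degree}
Let $\Gamma_1,\dots,\Gamma_m$ be lattices and $\lambda_j\in J(\Gamma_j)^*$.
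The kernel $H'$ of
$\lambda=\sum_j\lambda_j:\bigoplus_jH(\Gamma_j)\to\hat\pi^*$ satisfies
$\deg H'\geq0$.
\end{theorem}
\begin{proof}
By Proposition \ref{integrate}, after multiplying $\lambda$ by a power of
$p$ we can integrate each $\lambda_j$ to a homomorphism $f_j:\GG_j\to\PP$.
Put $\mathbf H=\bigoplus_jH(\Gamma_j)$, $\mathscr H=\prod_j\GG_j$ and
$f=\sum_jf_j$.

By Lemma \ref{special}(iii), the algebra
$\End(\mathbf H_0)\times\End(\mathbf H_1)$ acts on $\mathscr H_k$ up to
isogeny. In each factor the idempotents of rank one are conjugate. So Lemma
\ref{special}(ii) shows that an idempotent of rank $r$ cuts out an isogeny
factor of dimension $[L:\Qp]\,r$.

Let $u$ be a graded projector of $\mathbf H$ with kernel $H'$. Then
$u=\mu\circ\lambda$ for a graded map $\mu:\hat\pi^*\to\mathbf H$ involving
only finitely many vertices. For large $a$ we get
$(p^au)_k=(p^a\mu)_k\circ f_k$. Consequently
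\[
\dim\ker f_k\leq\dim\ker(p^au)_k=[L:\Qp]\dim_LH'.
\]

On the other hand, $\Lie f$ kills the image of $H'$ in each summand of
\eqref{lie}. The sum of these images is a $K\otimes_{\Qp}L$-module, so
\[
\dim_K\ker(\Lie f)[1/p]\geq\frac{[L:\Qp]}{[K:\Qp]}
\sum_{\iota,\pm}\bigl(\dim_LH'-\dim_L(H'\cap\Fil^\pm_\iota)\bigr).
\]
There are $2[K:\Qp]$ pairs $(\iota,\pm)$. Lemma \ref{semicont} now gives
$\deg H'\geq0$.
\end{proof}

\section{Variation of the lattice}

\subsection{Families of lattices}\label{family}

Let $\Gamma$ be a lattice of rank $n+1$, and choose $T$ to be the vertex
set of a subtree. By \cite[I.3]{Se}, the edges with exactly one endpoint in
$T$ can be labelled $e_j,e_j'$ $(0\leq j\leq n)$, with $e_j=\gamma_je_j'$
for a basis $\gamma_0,\dots,\gamma_n$ of $\Gamma$. Let $t_j$ be the
endpoint of $e_j$ in $T$.

Fix a basis $\xi_1,\xi_2,\xi_3$ of $\mathfrak g=\Lie G$ and a large integer
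$m$. Put $N=3(n+1)$. For $z\in\OO_F^N$, set
\[
u_j(z)=\exp\Bigl(p^m\sum_az_{j,a}\xi_a\Bigr),\qquad
\Gamma_z=\langle u_0(z)\gamma_0,\dots,u_n(z)\gamma_n\rangle .
\]
The element $u_j(z)$ fixes $e_j$. By ping-pong, $\Gamma_z$ is a lattice
with the same fundamental domain as $\Gamma$. We identify every
$H(\Gamma_z)$ with $H=\bigoplus_{t\in T}\sigma_t^*$. The grading and the
forms $\langle\ ,\ \rangle_\iota$ do not depend on $z$.

For each embedding $\tau:F\to L$, let $z_\tau$ be a set of $N$ variables.

\begin{lemma}\label{analytic}
Let $\tau=\iota|_F$. There are mutually orthogonal direct summands
$\FF^\pm_\iota\subset H\otimes L\langle z_\tau\rangle$ of rank $n$, whose
fibres at $z_\tau=\tau(z)$ are the $\Fil^\pm_\iota$ of $\Gamma_z$.
\end{lemma}
\begin{proof}
A component of $A_{e_j}$ is a Kummer covering $y^d=bw$ of an annulus with
coordinate $w$, where $p\nmid d$ and $b$ is a constant. For large $m$, the
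rigid analytic group $\exp(p^m\sum_a\OO\xi_a)$ acts on it, with $u$ sending
$y$ to $y\,(u(w)/w)^{1/d}$. On $F$-points this lift differs from the given
action by a homomorphism to $\Delta$. That homomorphism is trivial, because
the group of $F$-points is pro-$p$.

Let $S$ be the closed unit polydisc of dimension $N$ over $K$, and
$W_T=\bigcup_{t\in T}W_t$. In $W_T\times S$, glue $A_{e_j'}\times S$ to
$A_{e_j}\times S$ by $u_j(z)\gamma_j$. This gives a smooth family of curves
over $S$ with an action of $\Delta$, whose fibre at $z\in\OO_F^N$ is
$\Gamma_z\backslash\Sigma$. The family is proper, since the $U_t\times S$
cover it and are relatively compact in the $W_t\times S$. By Kiehl's
finiteness theorem \cite{Ki} and base change, its relative holomorphic
$1$-forms make up a finite projective $\OO(S)$-module compatible with
passage to fibres.

Extend scalars along $\iota$, take the $\pm$ part, and restrict to the
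$W_t\times S$. We obtain a map to $H\otimes L\langle z_\tau\rangle$, which
is injective on every fibre by Mayer--Vietoris. Let $\FF^\pm_\iota$ be its
image. Rank and orthogonality follow as in Lemma \ref{lagrange}.
\end{proof}

Let $R=L\langle z_\tau:\tau:F\to L\rangle$, and let $\KK$ be an algebraic
closure of its fraction field. The partial derivatives extend uniquely to
$\KK$. They act coordinatewise on $H_\KK=H\otimes\KK$. Let $D_\tau$ be the
set of partial derivatives in the variables $z_\tau$.

\subsection{The Kodaira--Spencer pairing}

The derivative of a period map is dual to a product of differential forms.
This goes back to Griffiths; for local systems see \cite{LL}. In our
setting it is a residue computation.

\begin{proposition}\label{KS}
Let $\tau=\iota|_F$, and let $x\in\FF^+_{\iota,\KK}$ and
$y\in\FF^-_{\iota,\KK}$ be nonzero. Then
$\langle\partial x,y\rangle_\iota\neq0$ for some $\partial\in D_\tau$.
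\end{proposition}
\begin{proof}
By orthogonality, $(x,y)\mapsto\langle\partial x,y\rangle_\iota$ is
bilinear over $L\langle z_\tau\rangle$, and the same formula gives its
extension to $\KK$. The common zeros of these pairings form a closed
subscheme of $\mathbf P(\FF^+_\iota)\times\mathbf P(\FF^-_\iota)$, which is
proper over $\operatorname{Spec}L\langle z_\tau\rangle$. It suffices to
show that its fibre at $0$ is empty.

After a finite extension of $L$, a point of this fibre gives nonzero
$\Gamma$-invariant forms $\omega\in\Omega^1(\Sigma_\iota)^+$ and
$\eta\in\Omega^1(\Sigma_\iota)^-$. Extend $\omega$ to a section $\omega_z$
of $\FF^+_\iota$. This is a family of forms on $W_T$ satisfying
\[
\omega_z|_{A_{e_i}}=u_i(z)\gamma_i\cdot\bigl(\omega_z|_{A_{e_i'}}\bigr),
\qquad 0\leq i\leq n.
\]
Let $\dot\omega$ be its derivative at $0$ with respect to $z_{j,a}$. Let
$\xi$ be the vector field through which $p^m\xi_a$ acts. Then
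$\dot\omega|_{A_{e_i}}-\gamma_i\cdot\dot\omega|_{A_{e_i'}}$ is zero for
$i\neq j$, and equals $d(\omega(\xi))$ for $i=j$. In
$\langle\dot\omega,\eta\rangle_\iota$, all residues cancel in pairs except
those at $e_j$ and $e_j'$. What remains is
\[
\langle\dot\omega,\eta\rangle_\iota
=\res_{t_j,e_j}\bigl(\omega(\xi)\,\eta\bigr).
\]

The product $Q=\omega\eta$ is $\Delta$-invariant, so it is a
$\Gamma$-invariant quadratic differential on $\Omega$. It is nonzero,
because $\Delta$ permutes the components of $\Sigma_\iota$ transitively and
so neither factor vanishes on a component. Our assumption says that
$Q(\xi)$ has zero residue along $e_j$, for all $j$ and all
$\xi\in\mathfrak g$. By $\Gamma$-invariance the same holds along $e_j'$.
The residue theorem then gives it along the edges of the finite subtree
spanned by $T$, and invariance gives it along every edge. This contradicts
Lemma \ref{B1}.
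\end{proof}

\begin{corollary}\label{transverse}
Each $\FF^\pm_{\iota,\KK}$ is the graph of an isomorphism
$A^\pm_\iota:H_{0,\KK}\to H_{1,\KK}$.
\end{corollary}
\begin{proof}
Suppose $0\neq x\in\FF^+_{\iota,\KK}\cap H_{i,\KK}$. Then
$\FF^+_{\iota,\KK}+H_{i,\KK}\neq H_\KK$, so some $y\neq0$ is orthogonal to
this sum. We have $y\in\FF^-_{\iota,\KK}$. Since $\partial x\in H_{i,\KK}$,
we get $\langle\partial x,y\rangle_\iota=0$ for all $\partial$, contrary to
Proposition \ref{KS}. The assertion for $\FF^-_\iota$ follows by taking
orthogonal complements.
\end{proof}

\begin{corollary}\label{cyclic}
The eigenspaces of $Z_\iota=(A^+_\iota)^{-1}A^-_\iota$ are lines, and no
eigenvalue is algebraic over $L$.
\end{corollary}
\begin{proof}
Let $Z_\iota a=ca$ with $a\neq0$, and put $b=A^+_\iota a$. Then $x=a+b$
lies in $\FF^+_{\iota,\KK}$ and $y=a+cb$ lies in $\FF^-_{\iota,\KK}$. Hence
$\langle a,a\rangle_\iota+c\langle b,b\rangle_\iota=0$. The form is
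symmetric, so differentiation gives
\[
2\langle\partial x,y\rangle_\iota=-(\partial c)\,\langle b,b\rangle_\iota .
\]
By Proposition \ref{KS}, $\langle b,b\rangle_\iota\neq0$ and
$\partial c\neq0$ for some $\partial$. An eigenspace of dimension $\geq2$
would contain some $a\neq0$ with $\langle b,b\rangle_\iota=0$, since $\KK$
is algebraically closed.
\end{proof}

\subsection{Existence of generic lattices}

\begin{definition}
A lattice is \emph{generic} if

(a) each $\Fil^\pm_\iota$ is the graph of an isomorphism
$A^\pm_\iota:H_0\to H_1$;

(b) the operators $A^{-1}A'$, for $A,A'$ among the $A_\iota^\pm$, generate
the algebra $\End_L(H_0)$.
\end{definition}

The next proposition is the only place where we use $F\neq\Qp$.

\begin{proposition}\label{dense}
If $F\neq\Qp$, the set of $z\in\OO_F^N$ for which $\Gamma_z$ is generic is
open and dense.
\end{proposition}
\begin{proof}
Conditions (a) and (b) define a Zariski open subset of
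$\operatorname{Spec}R$. The functions $\tau(z_{j,a})$ form a basis of the
$\Qp$-linear maps $F^N\to L$. So a nonzero element of $R$ cannot vanish on
a nonempty open subset of $\OO_F^N$. It is therefore enough to check (a)
and (b) over $\KK$, and (a) is Corollary \ref{transverse}.

Suppose that (b) fails. By Burnside's theorem there is a subspace
$V_0\subset H_{0,\KK}$ of dimension $r$, with $0<r<n$, such that
$V_1=A^\pm_\iota V_0$ is independent of $\iota$ and of the sign. Choose
$\iota,\iota'$ whose restrictions $\tau,\tau'$ to $F$ are distinct.

By Corollary \ref{cyclic}, $H_{0,\KK}$ is a cyclic module over
$\KK[Z_{\iota'}]$. Hence $V_0=\ker\chi(Z_{\iota'})$ for a monic divisor
$\chi$ of the characteristic polynomial. The coefficients of $\chi$ and the
entries of $A^\pm_{\iota'}$ are algebraic over the fraction field of
$L\langle z_{\tau'}\rangle$, so $D_\tau$ kills them. It follows that
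$V=V_0\oplus V_1$ is stable under $D_\tau$.

Now $V\cap\FF^+_{\iota,\KK}$ has dimension $r>0$. Choose $x\neq0$ in it.
The sum $V+\FF^+_{\iota,\KK}$ has dimension $n+r<2n$. Choose $y\neq0$
orthogonal to it. Then $y\in\FF^-_{\iota,\KK}$, and
$\langle\partial x,y\rangle_\iota=0$ for all $\partial\in D_\tau$. This
contradicts Proposition \ref{KS}.
\end{proof}

\begin{lemma}\label{stable}
Let $\Gamma_1,\dots,\Gamma_m$ be generic, and let
$H'\subset\bigoplus_jH(\Gamma_j)$ be a graded subspace with
$\deg H'\geq0$. Then $A^\pm_\iota H'_0=H'_1$ for all $\iota$ and both
signs, where $A^\pm_\iota$ acts on each summand.
\end{lemma}
\begin{proof}
By (a), the space $H'\cap\Fil^\pm_\iota$ injects into both $H'_0$ and
$H'_1$. So each term of $\deg H'$ is $\leq0$. A term is zero only if both
injections are bijective.
\end{proof}

\section{Application}

\subsection{Completions attached to a generic lattice}

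\begin{theorem}\label{main}
Let $\Gamma$ be generic of rank $n+1$, and let $v_1,\dots,v_n$ be a basis
of $H_0$. The map
\[
\hat\pi_0\to J(\Gamma)^{\oplus n},\qquad
x\mapsto(x\otimes v_1,\dots,x\otimes v_n),
\]
is surjective.
\end{theorem}
\begin{proof}
Let $(\lambda_1,\dots,\lambda_n)$ be a continuous linear form on
$J(\Gamma)^{\oplus n}$ that kills the image. This means that
$(v_1,\dots,v_n)$ lies in the kernel $H'$ of
$\sum_j\lambda_j:H^{\oplus n}\to\hat\pi^*$. By Theorem \ref{degree} and
Lemma \ref{stable}, we have $A^\pm_\iota H_0'=H_1'$ for all $\iota$ and
both signs.

By (b), $H_0'$ is then stable under the diagonal action of $\End(H_0)$. It
contains $(v_1,\dots,v_n)$, so $H'_0=H_0^{\oplus n}$. Hence
$H'=H^{\oplus n}$ and all the $\lambda_j$ vanish. The image is dense by
Hahn--Banach, and Lemma \ref{nakayama}(i) gives surjectivity.
\end{proof}

\begin{corollary}
If $\Gamma$ is generic, then $\End_{G^+}\Pi(\Gamma)=L$. If $F\neq\Qp$, the
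generic members of any family $(\Gamma_z)$ give uncountably many
isomorphism classes of representations $\Pi(\Gamma_z)$.
\end{corollary}
\begin{proof}
An endomorphism $\phi$ satisfies $\phi\circ v_1=\sum_jc_jv_j$ for some
$c_j\in L$. By density, $\phi(y_1)=\sum_jc_jy_j$ for all
$(y_j)\in\Pi(\Gamma)^{\oplus n}$. So $\phi=c_1$.

An isomorphism $\psi:\Pi(\Gamma)\to\Pi(\Gamma')$ induces a graded
isomorphism $H(\Gamma)\to H(\Gamma')$. Let $\ell$ be evaluation at $1$ on
$\Pi(\Gamma')$. The graph of the graded isomorphism is the kernel attached
to the forms $\ell\circ\psi$ and $-\ell$. If both lattices are generic,
Theorem \ref{degree} and Lemma \ref{stable} show that it intertwines the
$A^\pm_\iota$. Thus $\Pi(\Gamma)$ determines the characteristic polynomial
of $Z_\iota$. By Corollary \ref{cyclic}, this polynomial is an analytic
function of $z$ that is nowhere locally constant, so it takes uncountably
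many values.
\end{proof}

\subsection{Multiplicities in the quotients of $\hat\pi$}

\begin{corollary}\label{appl}
Suppose $F\neq\Qp$ and let $n\geq1$.

(i) There is a surjection $\hat\pi\to\Pi^{\oplus n}$, with $\Pi$ a
topologically irreducible unitary Banach representation of $G$.

(ii) There is a map $\pi\to\Pi^{\oplus n}$ with dense image, with $\Pi$ a
nonzero admissible unitary Banach representation of $G$.
\end{corollary}
\begin{proof}
Lattices exist \cite[II.1.5]{Se}, and their subgroups of finite index have
unbounded rank. By Proposition \ref{dense} there is a generic lattice
$\Gamma$ of rank at least $n+1$. Put $J=\Ind_{G^+}^GJ(\Gamma)$. Inducing
Theorem \ref{main} and discarding extra factors, we obtain a surjection
$\hat\pi\to J^{\oplus n}$.

For (i), take for $\Pi$ an irreducible quotient of $J$, which exists by
Lemma \ref{nakayama}(ii). For (ii), take $\Pi=\Ind_{G^+}^G\Pi(\Gamma)$. It
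is admissible, and $J$ is dense in it.
\end{proof}

\begin{corollary}\label{mult}
Let $\Pi$ be as in either part of Corollary \ref{appl}. Let $\Pi'$ be a
Banach representation of $G$ over a finite extension $L'$ of $L$. If there
is a nonzero map $\phi:\Pi\otimes_LL'\to\Pi'$, then
$\dim_{L'}\Hom_G(\pi\otimes_LL',\Pi')\geq n$.
\end{corollary}
\begin{proof}
Let $w_1,\dots,w_n$ be the components of $\pi\to\Pi^{\oplus n}$. Suppose
that $\sum_jc_j\,\phi\circ w_j=0$ with $c_j\in L'$. The map
$(y_j)\mapsto\sum_jc_j\phi(y_j)$ vanishes on a dense subspace of
$(\Pi\otimes_LL')^{\oplus n}$, so it is zero. Since $\phi\neq0$, all the
$c_j$ vanish.
\end{proof}

\appendix

\section{The formal Picard functor}\label{A}

Let $\Y$ be $\X$ or $\X_\Gamma$. For a finite local $\OO_K$-algebra $R$
with residue field $k$, put
\[
P_\Y(R)=H^1(\Y_k,\,1+\mathfrak m_R\OO_{\Y_R}).
\]
We extend $P_\Y$ to complete noetherian local rings by inverse limits. We
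write $H^1(\Y,\OO)$ for $\varprojlim_jH^1(\Y,\OO/p^j)$. It is the kernel
$\Lie P_\Y$ of $P_\Y(\OO_K[x]/x^2)\to P_\Y(\OO_K)$.

The curve $\X$ is not quasi-compact, but the irreducible components of its
special fibre are projective. The arguments for (i) and (iii) below are
those of \cite[Appendix A]{Pei}.

\begin{alemma}\label{A1}
Let $N$ be an $\OO_K$-module of finite length.

(i) $H^0(\Y,\OO\otimes N)=N^{\pi_0(\Y)}$.

(ii) The groups $H^1(\Y,\OO\otimes N)$ and $P_\Y(R)$ are the inverse limits
of the corresponding groups for the quasi-compact opens of $\Y$, which are
finite. They are thus profinite, functorially in $N$ and $R$.

(iii) $H^1(\Y,\OO)$ is torsion-free.
\end{alemma}
\begin{proof}
Exhaust $\Y$ by quasi-compact opens $\Y_j$ with $\pi_0(\Y_j)=\pi_0(\Y)$,
such that $\Y_{j+1}$ contains every irreducible component meeting $\Y_j$. A
function on $\Y_{j+1,k}$ is locally constant on $\Y_{j,k}$. By induction on
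the length $l$ of $N$, a section of $\OO\otimes N$ on $\Y_{j+l}$ is locally
constant on $\Y_j$. This gives (i).

It also gives the Mittag-Leffler condition for the sections of
$\OO\otimes N$ and of $1+\mathfrak m_R\OO_{\Y_R}$ on the $\Y_j$. So $H^1$
commutes with the limit over $j$. Both sheaves are successive extensions of
$\OO_{\Y_k}$, and $H^1(\Y_{j,k},\OO)$ is finite. This proves (ii).

By (i), the functor $N\mapsto H^1(\Y,\OO\otimes N)$ is left exact. Apply it
to the injections $p:\OO_K/p^j\to\OO_K/p^{j+1}$ and pass to the limit to
obtain (iii).
\end{proof}

\begin{alemma}\label{A2}
(i) For a proper ideal $I\subset R$, the kernel of $P_\Y(R)\to P_\Y(R/I)$
is $H^1(\Y_k,1+I\OO_{\Y_R})$.

(ii) $P_\Y$ preserves fibre products $R_1\times_{R_0}R_2$ with $R_1\to R_0$
surjective.

(iii) If $R\to R'$ is finite and faithfully flat, then $P_\Y(R)$ is the
equalizer of $P_\Y(R')\rightrightarrows P_\Y(R'\otimes_RR')$.
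\end{alemma}
\begin{proof}
Write $\mathscr U_R=1+\mathfrak m_R\OO_{\Y_R}$. By Lemma \ref{A1}(i), a
surjection of rings induces a surjection on $H^0(\mathscr U_R)$. So (i)
follows from the long exact sequence. Likewise (ii) follows from the
sequence
\[
1\to\mathscr U_{R_1\times_{R_0}R_2}\to
\mathscr U_{R_1}\times\mathscr U_{R_2}\to\mathscr U_{R_0}\to1,
\]
which is exact because $\Y$ is flat.

For (iii), choose an $\OO_K$-point on each connected component. Then
$P_\Y(R)$ classifies line bundles on $\Y_R$ that are trivial on $\Y_k$ and
rigidified along these points. By Lemma \ref{A1}(i), such objects have no
nontrivial automorphisms. An element of the equalizer therefore carries a
unique descent datum, and faithfully flat descent applies.
\end{proof}

These properties pass to $P_\Y^\varepsilon$, which is a direct summand of a
finite sum of copies of $P_\Y$.

\section{Residues of quadratic differentials}

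The following is the injectivity of Schneider's residue map in weight $4$;
see \cite{dS}. We include the proof.

\begin{alemma}\label{B1}
Let $\Gamma$ be a lattice and $Q$ a $\Gamma$-invariant quadratic
differential on $\Omega$, defined over a finite extension of $F$. If the
$1$-forms $Q(\xi)$, $\xi\in\mathfrak g$, have zero residue along every
edge, then $Q=0$.
\end{alemma}
\begin{proof}
For a vertex $s$, choose a coordinate $w$ on $\mathbf P^1$ in which $s$ is
the standard vertex. Let $|Q|_s$ be the sup norm of $Q/dw^2$ on the
affinoid above $s$. It does not depend on $w$. If $Q\neq0$, invariance lets
us scale $Q$ so that $\max_s|Q|_s=1$. Fix $s$ with $|Q|_s=1$. The reduction
$\bar Q$ is a nonzero quadratic differential on
$\mathbf P^1\smallsetminus\mathbf P^1(\Fq)$.

Given an edge at $s$, choose $w$ so that its annulus is $|\varpi|<|w|<1$,
and write $Q=\sum_ia_iw^i\,dw^2$ there. The residues for $\xi=\partial_w$
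and $\xi=w\partial_w$ give $a_{-1}=a_{-2}=0$. The bound at the other
endpoint gives $|a_i\varpi^{i+2}|\leq1$, so $|a_i|<1$ for $i\leq-3$. Thus
$\bar Q$ is regular at $w=0$. It is therefore regular on all of
$\mathbf P^1$, which is impossible.
\end{proof}

\end{document}
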